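\documentclass[a4paper,11pt]{amsart}

\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

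\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Zero divisors of Hecke eigenforms]{On the zero divisors of Hecke eigenforms on compact quaternionic Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zero divisors of holomorphic Hecke eigenforms on a compact quaternionic Shimura variety of any dimension become equidistributed as the weight grows. The result is unconditional, and is the compact counterpart of a theorem of Marshall on Hilbert modular varieties. It is deduced from a unique continuation estimate which involves only finitely many Hecke operators and no differential equation.
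\end{abstract}

\keywords{quaternionic Shimura varieties, Hecke eigenforms, zero divisors, unique continuation}

\maketitle

\section{Introduction}

The link between the mass of a holomorphic section and the position of its zeros was developed in \cite{NV, SZ}: if the masses of sections of high powers of a positive line bundle equidistribute, then so do their zeros. Rudnick \cite{Ru} applied this principle to Hecke eigenforms on the modular curve, for which mass equidistribution was later proved by Holowinsky and Soundararajan \cite{HS}. For Hilbert modular forms mass equidistribution is due to Marshall \cite{Ma} and Nelson \cite{Ne1}, and the equidistribution of zero divisors is deduced in \cite[Theorem 6]{Ma}. All these proofs of mass equidistribution use Fourier expansions at a cusp, so they do not apply to the Shimura varieties attached to division algebras.

In this paper we prove the equidistribution of zero divisors on these compact varieties, in every dimension. Let $F$ be a totally real field, let $B$ be a quaternion division algebra over $F$ which is split at exactly $r\geq 1$ real places, and let $X=\Gamma\backslash\HH^r$ be an associated congruence quotient of the product of $r$ upper half planes. Let $f$ run through non-zero holomorphic Hecke eigenforms on $X$ of weights $k=(k_1,\dots,k_r)$ with $|k|=k_1+\dots+k_r\to\infty$. Theorem \ref{main} states that
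\[
\frac{1}{|k|}\left([\dv f]-\frac{1}{4\pi}\sum_{i=1}^r k_i\frac{dx_i\wedge dy_i}{y_i^2}\right)\longrightarrow 0
\]
in the sense of currents. Nothing is assumed about the Hecke eigenvalues or the relative sizes of the $k_i$. The theorem rests on the following estimate, which is Theorem \ref{UC}: for each non-empty open set $U\subseteq X$ there are a finite set of primes $S$ and a constant $C$ such that
\begin{equation}\label{introUC}
\|\phi\|_{L^2(X)}\leq C\Bigl(\|\phi\|_{L^2(U)}+\sum_{\p\in S}\|(T_\p-\lambda_\p)\phi\|_{L^2(X)}\Bigr)
\end{equation}
for all complex numbers $\lambda_\p$ and all square integrable automorphic functions $\phi$ of any weight, holomorphic or not. In particular, $U$ carries a fixed positive proportion of the mass of every Hecke eigenform.

If \eqref{introUC} fails, there is a limit of mass measures whose support $Z$ is not the whole of $X$. We then count linearly independent Hecke translates in two ways, working modulo the translates whose supports are far from a given base point. Translates whose supports lie at different distances from the base point are independent, because a growing ball meets these supports one at a time; this first contact argument is modelled on the proof of Holmgren's uniqueness theorem. On the other hand, the Hecke relation at $\p$ removes a proportion of about $1/N\p$ of the degrees of freedom, and $\sum 1/N\p$ diverges. The difficulty is that many translates may lie at the same distance. These coincidences correspond to rational points of $\PSL_2(\R)^r$ on a Lipschitz set of dimension up to $2r-1$, and for $r\geq2$ our bound for their number is far larger than the saving given by the divergence of $\sum 1/N\p$ (see Remark \ref{remdim}). We therefore use two ranges of primes. The primes of the first range make the proportion of independent translates small. After that, a sparse random set of much larger primes is enough to make it decay very fast, and such a set creates only a bounded average number of coincidences.

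Estimates similar to \eqref{introUC}, with the Laplacian in place of the Hecke operators, were proved for hyperbolic surfaces by Dyatlov and Jin \cite{DJ}, and mass equidistribution is known for Hecke--Maass forms \cite{Li, SS}. These results depend on invariance under a flow, which is not available for holomorphic forms. The use of Hecke relations to constrain quantum limits goes back to Rudnick and Sarnak \cite{RS}, and their combination with Diophantine separation to Bourgain and Lindenstrauss \cite{BL}. Those arguments bound the mass of thin sets from above, whereas we need to bound the mass of open sets from below.

We do not prove that the mass itself equidistributes; for this stronger conjecture, and for the obstacles met by the method of \cite{HS} in the compact case, see \cite{Ne2}. Our proof is by contradiction, and gives no explicit value for $C$ and no rate of convergence.

Implied constants may depend on $X$, on the set of primes $\PP$ of \S\ref{sectrees} and on the subsets of $X$ under consideration, but not on the finite sets of primes or on the weights.

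\section{Quaternionic Shimura varieties}

This section fixes the notation for Shimura varieties and Hecke operators, and records the two bounds towards the Ramanujan conjecture which are used later. General references are \cite{Vo, JL}.

\subsection{Quaternion algebras}\label{secquat}
Let $\tau_1,\dots,\tau_r$ be the real places of $F$ at which $B$ is split, and fix isomorphisms $B_{\tau_i}\simeq\M_2(\R)$. Write $\nr$ and $\tr$ for the reduced norm and trace, $F_+$ for the group of totally positive elements of $F$, and $B^+$ (resp. $B^1$) for the group of elements of $B$ with norm in $F_+$ (resp. of norm $1$). The group $B^+$ acts by isometries on $\HH^r$, equipped with the product of the hyperbolic metrics. A hat denotes finite ad\`eles.

Fix a compact open subgroup $K\subseteq\widehat B^\times$ and a maximal order $\OO_B$ with $K\subseteq\widehat\OO_B^\times$. Put $\Gamma=B^+\cap K$ and $D=B^+K$. By the norm theorem and strong approximation for $B^1$, the set $D$ is the open subgroup of $\widehat B^\times$ of elements with norm in $F_+\nr(K)$. The quotient
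\[
X=\Gamma\backslash\HH^r=B^+\backslash(\HH^r\times D)/K
\]
is a compact connected orbifold, on which we normalize the volume to be $1$. Every connected component of a Shimura variety attached to $B^\times$ is of this form.

Let $\Psi$ be a function on $\HH^r\times D$ which is left invariant under $B^+$ and right invariant under a compact open subgroup $K'\subseteq D$. We write $\E\Psi$ for its mean over $B^+\backslash(\HH^r\times D)/K'$. This is independent of $K'$ and invariant under right translation by $D$. We use the same notation for monotone limits of such functions.

\subsection{Trees}\label{sectrees}
Fix any finite set of primes of $F$ outside which $B_\p\simeq \M_2(F_\p)$, the group $K$ has $K_\p=\GL_2(\OO_{F,\p})$ as a direct factor, and the norm $q_\p$ of $\p$ is at least $16$. Let $\PP$ be the set of primes $\p$ outside this set whose uniformizer $\varpi_\p$, viewed as an id\`ele, lies in $F_+\cdot(\nr(K)\cap K)$. This is a ray class condition, so $\PP$ has positive natural density. In particular, the set
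\[
\PP(Q)=\{\p\in\PP: Q<q_\p\leq 2Q\}
\]
has $\gg Q/\log Q$ elements for large $Q$.

For $\p\in\PP$ let $\TT_\p=B_\p^\times/F_\p^\times K_\p$ be the vertex set of the Bruhat--Tits tree, with base vertex $o$, and let $\Omega_\p$ be the set of the $q_\p+1$ neighbours of $o$. Let $\TT$ be the set of elements of $\prod_{\p\in\PP}\TT_\p$ with almost all coordinates equal to $o$; its base point is also denoted $o$. We write $x'\sim_\p x$ if $x'$ and $x$ are adjacent at $\p$ and agree elsewhere. The groups $K$ and $B^\times$ act on $\TT$, and the group $G=\bigoplus_{\p\in\PP}B_\p^\times$ acts transitively. By the definition of $\PP$ we have $G\subseteq D$, and each $\varpi_\p$ acts trivially on $X$. Hence for $\xi\in\HH^r\times D$ and $x=go\in\TT$, with $g\in G$, the image of $\xi g$ in $X$ depends only on $\xi$ and $x$. We denote it by $\xi x$.

For a finite set $S\subseteq\PP$ put
\[
\Omega_S=\prod_{\p\in S}\Omega_\p,\qquad \Omega_S^+=\prod_{\p\in S}(\Omega_\p\cup\{o\}),\qquad d_S=\prod_{\p\in S}q_\p .
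\]
We view the first two as subsets of $\TT$, with coordinates $o$ outside $S$. Let $\St_S\subseteq\C^{\Omega_S}$ be the space of functions whose sum over any one coordinate is zero, with the standard inner product; thus $\St_\emptyset=\C$. It has dimension $d_S$. Since $\SL_2(\OO_{F,\p})$ is doubly transitive on $\Omega_\p$, the space $\St_S$ is irreducible under $\prod_{\p\in S}\SL_2(\OO_{F,\p})$.

\subsection{Automorphic functions}\label{secaut}
A \emph{multiplier} is a continuous map $j$ from $B^+\times\HH^r$ to the unitary group of a finite dimensional Hilbert space such that $j(\beta\beta',z)=j(\beta,\beta'z)j(\beta',z)$ and $j(a,z)=1$ for $a\in F_+$.

\begin{definition}
An \emph{automorphic function} with multiplier $j$ is a locally square integrable function $\phi$ on $\HH^r\times D$, with values in this Hilbert space, such that $\phi(\beta z,\beta g\kappa)=j(\beta,z)\phi(z,g)$ for all $\beta\in B^+$ and $\kappa\in K$.
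\end{definition}

Restriction to $\HH^r\times\{1\}$ identifies automorphic functions with functions on $\HH^r$ satisfying $\phi(\gamma z)=j(\gamma,z)\phi(z)$ for $\gamma\in\Gamma$. The pointwise norm $|\phi|$ is a function on $X$; we write $\|\phi\|$ and $\|\phi\|_U$ for its $L^2$-norms on $X$ and on $U\subseteq X$. For $\p\in\PP$ the function $\phi$ is right invariant under $F_\p^\times K_\p$, and the Hecke operator
\[
(T_\p\phi)(\xi)=\sum_{y\in\Omega_\p}\phi(\xi y)
\]
acts on automorphic functions with norm at most $q_\p+1$. Here and below, inside the argument of a function which is invariant under $F_\p^\times K_\p$, a vertex stands for any of its representatives.

Let $k\in\Z_{>0}^r$. A \emph{modular form of weight $k$} on $X$ is a holomorphic function $f$ on $\HH^r$ such that $\phi_f=y_1^{k_1/2}\cdots y_r^{k_r/2}f$ is automorphic for the multiplier $\prod_i\bigl((c_iz_i+d_i)/|c_iz_i+d_i|\bigr)^{k_i}$, where $(c_i,d_i)$ is the bottom row of $\beta$ at $\tau_i$. We call $f\neq0$ a \emph{Hecke eigenform} if $\phi_f$ is an eigenfunction of $T_\p$ for all $\p\in\PP$. This includes the non-zero restrictions to $X$ of eigenforms in the ad\`elic sense.

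\subsection{Bounds for Hecke eigenvalues}\label{secbounds}
For a finite set $S\subseteq \PP$, let $K(S)$ be the subgroup of $K$ acting trivially on $\Omega_S$, and put $X_S=B^+\backslash(\HH^r\times D)/K(S)$. Let $L^2_0(X_S)$ be the orthogonal complement of the locally constant functions in $L^2(X_S)$. It has an orthonormal basis of joint eigenfunctions of the positive Laplacian $\Delta$ and of the operators $T_\q$ for $\q\in\PP\setminus S$. By the Jacquet--Langlands correspondence \cite{JL}, the Hecke eigenvalues of such a function are $q_\q^{1/2}a_\q(\sigma)$, where $\sigma$ is a unitary cuspidal representation of $\GL_2$ over $F$ and $a_\q(\sigma)$ is the sum of its Satake parameters. The conductor exponent of $\sigma$ is at most $2$ at the primes in $S$, and the part of the conductor prime to $S$ is bounded in terms of $K$. So if the Laplace eigenvalue is at most $\Lambda$, with $\Lambda\geq 2$, the analytic conductor satisfies
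\begin{equation}\label{cond}
\log C(\sigma)\ll\log(d_S\Lambda).
\end{equation}
The bound $|a_\q(\sigma)|\leq 2q_\q^{1/4}$ of Gelbart and Jacquet \cite{GJ} gives
\begin{equation}\label{gap}
\|T_\q\Psi\|\leq 2q_\q^{3/4}\|\Psi\|\qquad\text{for }\Psi\in L_0^2(X_S)\text{ and }\q\in\PP\setminus S.
\end{equation}
On average over $\q$ one has the following standard improvement.

\begin{lemma}\label{lemRS}
For $\sigma$ as above and $Q\geq 2$ we have
\[
\sum_{\q\in\PP(Q)\setminus S}|a_\q(\sigma)|^4\ll\frac{Q}{\log Q}\log(C(\sigma)Q).
\]
\end{lemma}

\begin{proof}
If $\sigma$ is dihedral, then $|a_\q(\sigma)|\leq2$. Otherwise $\Ad\sigma$ is cuspidal on $\GL_3$ by \cite{GJ}. Let $L(s)=L(s,\Ad\sigma\times\Ad\sigma)$. The Dirichlet series $-L'/L$ has non-negative coefficients, and $\q$ contributes the term $(|a_\q(\sigma)|^2-1)^2q_\q^{-s}\log q_\q$. For $0<\eta\leq 2$ one has
\[
-\frac{L'}{L}(1+\eta)\leq\frac1\eta+O(1+\log C(\sigma)).
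\]
Indeed, take real parts in the logarithmic derivative of the Hadamard product of the completed $L$-function multiplied by $s(s-1)$, and discard the zeros, which all contribute with the favourable sign (this is carried out for $F=\Q$ in \cite[Lemmas 2.1 and 2.3]{ST}, and the argument is the same for any fixed $F$). The choice $\eta=1/\log Q$ gives the lemma.
\end{proof}

\section{Ranks of Hecke translates}\label{secrank}

In this section we show that the Hecke relations leave very few degrees of freedom to a function on a Hecke orbit which vanishes at the points lying in a given ball. We fix an embedded open geodesic ball $V\subseteq X$, of volume $\delta>0$, and complex numbers $(\lambda_\p)_{\p\in\PP}$ such that
\begin{equation}\label{nontriv}
\lambda_\p^2\neq(q_\p+1)^2\qquad\text{for all }\p\in\PP.
\end{equation}

\subsection{The rank function}
Let $\C[\TT]$ be the vector space with basis $(e_x)_{x\in\TT}$; it contains $\C^{\Omega_S}$ and $\St_S$. We call \emph{Hecke relations} the elements
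\[
\sum_{x'\sim_\p x}e_{x'}-\lambda_\p e_x\qquad(x\in\TT,\ \p\in\PP).
\]
For $\xi\in\HH^r\times D$, let $N(\xi)$ be the span of the Hecke relations and of the $e_x$ with $\xi x\in V$.

\begin{definition}
The \emph{rank} of a finite dimensional subspace $E\subseteq\C[\TT]$ is
\[
\rk(E)=\E\dim\bigl((E+N(\xi))/N(\xi)\bigr).
\]
\end{definition}

The dimension is a decreasing limit of functions depending on finitely many of the conditions $\xi x\in V$, so its mean is defined. The rank is monotone and subadditive, it is at most $\dim E$, and it depends only on the image of $E$ modulo the Hecke relations. Since $N(\xi g)=g^{-1}N(\xi)$, we also have $\rk(gE)=\rk(E)$ for $g\in G$.

Let $W_S(\xi)$ be the space of functions $\psi$ on $\Omega_S^+$ such that
\begin{itemize}
\item $\psi(x)=0$ whenever $\xi x\in V$;
\item $\sum_{x'\sim_\p x}\psi(x')=\lambda_\p\psi(x)$ whenever $\p\in S$ and $x_\p=o$.
\end{itemize}
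Let $W_S'(\xi)\subseteq\St_S$ be the image of $W_S(\xi)$ under restriction to $\Omega_S$ followed by orthogonal projection, and put $\rho_S=\E\dim W_S'/d_S$. A linear form on $\C[\TT]/N(\xi)$ restricts to an element of $W_S(\xi)$, and its restriction to $\St_S$ is determined by the corresponding element of $W'_S(\xi)$. Therefore
\begin{equation}\label{rkrho}
\rk(\St_S)\leq\rho_Sd_S.
\end{equation}
We also need the space $W_S^0(\xi)$ of those $\psi\in\St_S$ which vanish at all $x\in\Omega_S$ with $\xi x\in V$.

\subsection{Equivariant families}
Let $W$ be one of the families $W_S^0$ and $W_S'$. Then $W(\xi)$ depends only on the set $\{x\in\Omega_S^+:\xi x\in V\}$, and $W(\xi\kappa)=\kappa^{-1}W(\xi)$ for $\kappa\in K$. Put $\rho=\E\dim W/d_S$. Let $\Pi(\xi)$ be the orthogonal projection of $\St_S$ onto $W(\xi)$, and put $\Pi_0=\Pi-\rho\cdot\mathrm{id}$. These are matrix valued functions on $X_S$; for such functions we write $\|\Psi\|^2=\E\operatorname{trace}(\Psi^*\Psi)$.

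\begin{lemma}\label{lemspan}
The entries of $\Pi_0$ belong to $L_0^2(X_S)$, and $\|\Pi_0\|^2=\rho(1-\rho)d_S$. If $\rho>0$ and $\q\in\PP\setminus S$ has norm $q$, then
\[
\E\dim\sum_{y\in\Omega_\q}W(\xi y)\geq\frac{(q+1)^2\rho^2d_S^2}{(q+1)^2\rho^2d_S+\|T_\q\Pi_0\|^2}.
\]
\end{lemma}

\begin{proof}
Let $\overline\Pi$ be the projection of $\Pi$ to the locally constant functions. It is a function on $B^+\backslash D/K(S)$, so by strong approximation it is right invariant under $\widehat B^1$. It also satisfies $\overline\Pi(g\kappa)=\kappa^{-1}\overline\Pi(g)\kappa$ for $\kappa\in K$. Its values thus commute with $\prod_{\p\in S}\SL_2(\OO_{F,\p})$, and are scalar by Schur's lemma. Its trace is a locally constant function on the connected space $X$, so $\overline\Pi=\rho\cdot\mathrm{id}$. The first two assertions follow, because $\|\Pi\|^2=\rho d_S$.

The matrix $H=(T_\q\Pi)(\xi)$ is positive semidefinite with image $\sum_yW(\xi y)$, and $(\operatorname{trace}H)^2\leq\operatorname{rank}(H)\operatorname{trace}(H^2)$. By the Cauchy--Schwarz inequality, $\E\operatorname{rank}(H)\geq(\E\operatorname{trace}H)^2/\|T_\q\Pi\|^2$, which is the stated bound.
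\end{proof}

\begin{lemma}\label{lemtail}
For $\Lambda\geq2$, let $\Pi_{>\Lambda}$ be the projection of $\Pi_0$ to the Laplace eigenspaces of eigenvalue greater than $\Lambda$. Then $\|\Pi_{>\Lambda}\|^2\ll d_S|\Omega_S^+|\Lambda^{-1/2}$.
\end{lemma}

\begin{proof}
Let $p_s$ be the heat kernel of $\HH^r$. For a function $\Psi$ on $X_S$ put
\[
\mathcal{E}_s(\Psi)=\langle(1-e^{-s\Delta})\Psi,\Psi\rangle=\frac12\,\E\int_{\HH^r}p_s(z,z')\,|\Psi(z,g)-\Psi(z',g)|^2\,dz'.
\]
The squared Hilbert--Schmidt distance between $\Pi(z,g)$ and $\Pi(z',g)$ is at most $d_S$, and it is zero unless $1_V((z,g)x)\neq1_V((z',g)x)$ for some $x\in\Omega_S^+$. By the invariance of $\E$ we get $\mathcal{E}_s(\Pi)\leq d_S|\Omega_S^+|\mathcal{E}_s(1_V)$. Since $V$ has smooth boundary, $\mathcal{E}_s(1_V)\ll s^{1/2}$. Now take $s=1/\Lambda$.
\end{proof}

\subsection{Small primes}
Since $\PP$ has positive density, we may fix an integer $M\geq2$ such that, for all large integers $P$, the set $S_1=\{\p\in\PP:P<q_\p\leq P^M\}$ satisfies
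\begin{equation}\label{S1}
\sum_{\p\in S_1}\frac1{q_\p}\geq\frac{16}{\delta},\qquad \log|\Omega_{S_1}^+|\ll P^M .
\end{equation}

\begin{proposition}\label{propsmall}
For large $P$ we have $\E\dim W_{S_1}\leq e^{-\sqrt P/4}d_{S_1}$. In particular, $\rho_{S_1}\leq e^{-\sqrt P/4}$.
\end{proposition}

\begin{proof}
Put $\epsilon=4/\sqrt P$, which we may assume is at most $1/2$. For $J\subseteq S_1$ put $\rho_J^0=\E\dim W_J^0/d_J$, so that $\rho^0_\emptyset=1-\delta$. Let $\q\in S_1\setminus J$ have norm $q$, and write $\rho=\rho_J^0$ and $\rho'=\rho^0_{J\cup\{\q\}}$. The space $W^0_{J\cup\{\q\}}(\xi)$ is the kernel of the summation map $\bigoplus_{y\in\Omega_\q}W_J^0(\xi y)\to\St_J$. Hence Lemma \ref{lemspan} and \eqref{gap} give
\[
q\rho'\leq(q+1)\rho-\frac{\rho}{\rho+\epsilon(1-\rho)}=q\rho-\frac{\rho(1-\epsilon)(1-\rho)}{\rho+\epsilon(1-\rho)},
\]
which also holds if $\rho=0$. By induction $\rho'\leq\rho\leq1-\delta$, and therefore
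\[
\rho'\leq\rho-\frac{\delta\rho}{2q(\rho+\epsilon)}.
\]
The function $\Phi(\rho)=\rho+\epsilon\log\rho$ is concave with derivative $(\rho+\epsilon)/\rho$. So if $\rho'>0$, then $\Phi(\rho')\leq\Phi(\rho)-\delta/(2q)$. Since $\Phi(\rho_\emptyset^0)\leq 1$, we obtain in all cases
\begin{equation}\label{rho0}
\rho_J^0\leq e^{1/\epsilon}\prod_{\p\in J}e^{-a/q_\p},\qquad\text{where }a=\frac{\delta}{2\epsilon}.
\end{equation}

Now $\Omega_{S_1}^+$ is the disjoint union of the $\Omega_J$ for $J\subseteq S_1$. List the sets $J$ in an order of non-decreasing cardinality. If $\psi\in W_{S_1}(\xi)$ vanishes on $\Omega_{J'}$ for all $J'$ preceding $J$, then its restriction to $\Omega_J$ lies in $W_J^0(\xi)$. Thus $\dim W_{S_1}(\xi)\leq\sum_J\dim W_J^0(\xi)$, and \eqref{rho0} gives
\[
\E\dim W_{S_1}\leq e^{1/\epsilon}\prod_{\p\in S_1}\bigl(1+q_\p e^{-a/q_\p}\bigr).
\]
For large $P$ we have $4\leq a\leq q_\p$, so the factor at $\p$ is at most $1+q_\p-a/2\leq q_\p e^{-a/(4q_\p)}$. By \eqref{S1} the product is at most $d_{S_1}e^{-2/\epsilon}$, and the proposition follows.
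\end{proof}

\subsection{Large primes}
We write $\Av_{Q,m}$ for the average over all subsets $S\subseteq\PP(Q)$ with $m$ elements. Keeping $P$ and $S_1$ as above, we choose
\begin{equation}\label{Qm}
Q=e^{\sqrt P/4},\qquad m=P^{2M+1}=(4\log Q)^{4M+2}.
\end{equation}
For large $P$ the sets $S_1$ and $\PP(Q)$ are disjoint, and $m\leq|\PP(Q)|/2$.

\begin{proposition}\label{proplarge}
There is $c>0$ such that $\Av_{Q,m}\rho_{S_1\cup S}\leq\exp(-cP^{M+1/4})$ for large $P$.
\end{proposition}

\begin{proof}
Let $J$ be the union of $S_1$ and fewer than $m$ primes of $\PP(Q)$, and let $\q\in\PP(Q)\setminus J$ have norm $q$. Write $\rho=\rho_J$ and $d=d_J$, and let $\Pi_0$ be attached to the family $W_J'$.

An element $\psi\in W_{J\cup\{\q\}}(\xi)$ has slices $\psi_y\in W_J(\xi y)$ for $y\in\Omega_\q$ and $\psi_o\in W_J(\xi)$, which satisfy $\sum_y\psi_y=\lambda_\q\psi_o$. Hence $W'_{J\cup\{\q\}}(\xi)$ is a subquotient of the space of tuples in $\bigoplus_yW'_J(\xi y)$ whose sum lies in $W_J'(\xi)$. This gives
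\[
qd\,\rho_{J\cup\{\q\}}\leq(q+2)\rho d-\E\dim\sum_yW_J'(\xi y).
\]
In particular $\rho_{J\cup\{\q\}}\leq(1+2/Q)\rho$. By Proposition \ref{propsmall} and induction, $\rho\leq 2/Q$ for all the sets $J$ under consideration. If $\rho>0$, Lemma \ref{lemspan} gives the sharper inequality
\begin{equation}\label{step}
\rho_{J\cup\{\q\}}\leq\Bigl(1+\frac2Q\Bigr)\rho-\frac{Q\rho^2d}{(q+1)^2\rho^2d+\|T_\q\Pi_0\|^2}.
\end{equation}

Suppose that $\rho\geq e^{-m}$. We estimate the mean of the denominator over $\q\in\PP(Q)\setminus J$. Its first term is $\ll Q\rho d$. For the second term, split $\Pi_0$ at the Laplace eigenvalue $\Lambda=Q^{8m}$. Since $|\Omega_J^+|\leq Q^{2m}$ for large $P$, Lemma \ref{lemtail} gives
\[
\|T_\q\Pi_{>\Lambda}\|^2\ll Q^2\cdot dQ^{2m}Q^{-4m}\ll\rho d.
\]
Expand $\Pi_0-\Pi_{>\Lambda}$ in joint eigenfunctions. By \eqref{cond}, the representations $\sigma$ which occur have $\log C(\sigma)\ll m\log Q$. By Lemma \ref{lemRS} and the Cauchy--Schwarz inequality, the mean of $|a_\q(\sigma)|^2$ is $\ll R$, where $R=(m\log Q)^{1/2}$. As $\|\Pi_0\|^2\leq\rho d$, the mean of the denominator in \eqref{step} is $\ll QR\rho d$. By the convexity of $x\mapsto1/x$, and because $R=o(Q)$, the mean of $\rho_{J\cup\{\q\}}$ is at most $(1-c_1/R)\rho$ for some constant $c_1>0$.

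If instead $\rho<e^{-m}$, then $\rho_{J\cup\{\q\}}\leq 2e^{-m}$ for every $\q$. Choosing the $m$ elements of $S$ one at a time, uniformly and without repetition, we obtain
\[
\Av_{Q,m}\rho_{S_1\cup S}\leq e^{-c_1m/R}+2me^{-m}.
\]
The result follows, since $m/R=2P^{M+1/4}$.
\end{proof}

This saving is large enough to pay for the removal of all the small primes.

\begin{theorem}\label{thmrank}
With $Q$ and $m$ as in \eqref{Qm}, we have $\Av_{Q,m}\bigl(\rk(\C^{\Omega_S})/|\Omega_S|\bigr)\to0$ as $P\to\infty$.
\end{theorem}

\begin{proof}
Let $\p\in S_1$ have norm $q$, and for $y\in\Omega_\p$ choose $g_y\in B_\p^\times$ with $g_yo=y$. The vector $e_o-(q+1)^{-1}\sum_{x\sim_\p y}e_x$ lies in $g_y\St_{\{\p\}}$, and is congruent to $e_o-\lambda_\p(q+1)^{-1}e_y$ modulo the Hecke relations. The sum of these vectors over $y$ is congruent to $\bigl(q+1-\lambda_\p^2/(q+1)\bigr)e_o$, and the coefficient is non-zero by \eqref{nontriv}. Taking tensor products over $\p\in S_1$, we see that, modulo the Hecke relations, $\St_S$ is contained in a sum of $|\Omega_{S_1}|$ translates of $\St_{S_1\cup S}$ by elements of $G$. So \eqref{rkrho} gives
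\[
\rk(\St_S)\leq|\Omega_{S_1}|\rk(\St_{S_1\cup S})\leq|\Omega_{S_1}|^2\rho_{S_1\cup S}\,|\Omega_S|.
\]
By \eqref{S1} and Proposition \ref{proplarge}, the average of $\rk(\St_S)/|\Omega_S|$ tends to $0$. Finally, the codimension of $\St_S$ in $\C^{\Omega_S}$ is at most $(m/Q)|\Omega_S|$, and $m/Q\to0$.
\end{proof}

\section{Distance functions}\label{secdist}

We now show that the distance to a closed subset of $X$ takes many different values on a Hecke orbit. Throughout the section $Z\subsetneq\HH^r$ is a non-empty closed $\Gamma$-invariant set, and $t(z)$ is the distance from $z$ to $Z$. We also view $t$ as a function on $X$. The facts we use about Lipschitz and concave functions can be found in \cite{EG, Ro}.

\subsection{Separation of rational points}
For $R\geq1$, let $\BB(R)\subseteq\PSL_2(\R)^r$ be the set of images of those $\beta\in B^+$ such that $\nr(\beta)\in\OO_F^\times$ and $\mathfrak{d}\beta\subseteq\OO_B$ for some non-zero ideal $\mathfrak{d}\subseteq\OO_F$ of norm at most $R$. Fix a Riemannian metric on $\PSL_2(\R)$.

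\begin{lemma}\label{lemsep}
Let $\mathcal{C}\subseteq\PSL_2(\R)^r$ be compact, and let $I\subseteq\{1,\dots,r\}$ have $s\geq1$ elements. The number of $\beta\in\BB(R)\cap\mathcal{C}$ whose projection to $\PSL_2(\R)^I$ lies in a given ball of radius $R^{-1/s}$ is bounded independently of $R$ and of the ball.
\end{lemma}

\begin{proof}
After multiplying by units, we may assume that $\nr(\beta)$ belongs to a fixed finite set, so it is enough to count elements of a given norm $u$. Their normalizations $\beta/\sqrt u$ lie in a fixed compact subset of $\SL_2(\R)^r$. For $c>0$, the projections of these normalizations to $\SL_2(\R)^I$ are covered by $O_c(1)$ sets of diameter $cR^{-1/s}$. Suppose that two distinct elements $\beta$ and $\beta'$, with ideals $\mathfrak{d}$ and $\mathfrak{d}'$, fall in the same set. Then $\gamma=\beta'\beta^{-1}$ lies in $B^1$ and $\mathfrak{d}\mathfrak{d}'\gamma\subseteq\OO_B$. Since $B$ is a division algebra,
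\[
\nr(\gamma-1)=2-\tr(\gamma)
\]
is a non-zero element of $(\mathfrak{d}\mathfrak{d}')^{-1}$, so its norm to $\Q$ has absolute value at least $R^{-2}$. On the other hand it is $O(c^2R^{-2/s})$ at $\tau_i$ for $i\in I$, and $O(1)$ at all other real places. This is impossible for small $c$.
\end{proof}

\subsection{Level sets}

\begin{proposition}\label{propties}
There is a compact set $A\subseteq\HH^r$ of positive measure, mapping injectively to $X$, such that $\max_At<\max_Xt$ and such that, uniformly for almost all $z\in A$ and all $R\geq1$,
\[
\#\{\beta\in\BB(R):\beta z\in A,\ t(\beta z)=t(z)\}\ll R^{2-1/r}.
\]
\end{proposition}

\begin{proof}
Near a point outside $Z$, the function $t$ is an infimum of smooth functions with uniformly bounded second derivatives. In Euclidean coordinates it is therefore locally the sum of a smooth function and a concave function. It follows that:
\begin{itemize}
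\item $t$ is differentiable on a subset $Y$ of full measure of $\HH^r\setminus Z$, and $\nabla t$ is continuous on $Y$ (\cite[Theorem 25.5]{Ro});
\item $\nabla t$ is locally of bounded variation, so it is locally Lipschitz after the removal of a set of arbitrarily small measure (\cite[\S6.3 and \S6.6]{EG}).
\end{itemize}
Also $\nabla t\neq0$ on $Y$, because $t$ decreases at unit speed in the direction of a nearest point of $Z$.

Write $\nabla_i$ for the gradient in the $i$-th factor. Choose $z_0\in Y$ for which $I=\{i:\nabla_it(z_0)\neq0\}$ has the largest possible cardinality $s$. At all points of $Y$ near $z_0$ we have $\nabla_it\neq0$ for $i\in I$ by continuity, and hence $\nabla_it=0$ for $i\notin I$ by maximality. As $t$ is Lipschitz, on a small product neighbourhood $O_I\times O'$ of $z_0$ it depends only on $z_I=(z_i)_{i\in I}$; we view it as a function on $O_I$. Again by continuity, the derivative of $t$ in some fixed direction is bounded below by a positive constant almost everywhere near $z_0$. After shrinking $O_I$, the level sets of $t$ in $O_I$ are thus contained in graphs of uniformly Lipschitz functions of $2s-1$ real variables. Each of them is covered by $O(\epsilon^{1-2s})$ balls of radius $\epsilon$, uniformly in the level and in $0<\epsilon\leq1$.

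Choose a compact set $A_I\subseteq O_I$ of positive measure on which $\nabla t$ exists and is Lipschitz. Identify the unit tangent bundle of $\HH$ with $\PSL_2(\R)$. Then
\[
\vartheta(z)=\bigl(\nabla_it(z)/|\nabla_it(z)|\bigr)_{i\in I}
\]
defines a Lipschitz map $A_I\to\PSL_2(\R)^I$. Let $A$ be a compact subset of $A_I\times O'$ of positive measure which maps injectively to $X$. Since $\nabla t\neq0$ on $A$, no point of $A$ is a maximum of $t$.

Two Lipschitz functions have the same differential almost everywhere on the set where they agree. Apply this to $t$ and $t\circ\beta$, for each of the countably many $\beta\in B^+$. We find that for almost all $z\in A$, every $\beta$ with $\beta z\in A$ and $t(\beta z)=t(z)$ carries $\nabla t(z)$ to $\nabla t(\beta z)$, and so satisfies
\[
(\beta_i)_{i\in I}=\vartheta(\beta z)\vartheta(z)^{-1}.
\]
Here $(\beta z)_I$ lies in the level set of $t$ through $z_I$. Taking $\epsilon=R^{-1/s}$, we see that these projections are covered by $O(R^{2-1/s})$ balls of radius $R^{-1/s}$. The condition $\beta A\cap A\neq\emptyset$ confines $\beta$ to a fixed compact set. Since $s\leq r$, Lemma \ref{lemsep} concludes the proof.
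\end{proof}

\subsection{Values on Hecke orbits}
Fix $A$ as in Proposition \ref{propties} and identify it with its image in $X$. Define
\[
v_S(\xi)=\#\{t(\xi x):x\in\Omega_S,\ \xi x\in A\}.
\]

\begin{theorem}\label{thmvalues}
If $Q$ is large and $m\leq Q^{1/(2r)}$, then $\Av_{Q,m}\bigl(\E v_S/|\Omega_S|\bigr)\gg1$.
\end{theorem}

\begin{proof}
Say that $x,x'\in\TT$ are \emph{tied} at $\xi$ if $\xi x$ and $\xi x'$ lie in $A$ and $t(\xi x)=t(\xi x')$. For a finite set $J\subseteq\PP$, let $\Sigma_J$ be the set of $y\in\TT$ such that $y_\p$ is at distance $2$ from $o$ for $\p\in J$ and $y_\p=o$ otherwise. Then $|\Sigma_J|=d_J|\Omega_J|$. Let $\nu_J$ be the mean number of $y\in\Sigma_J$ which are tied with $o$. We claim that
\begin{equation}\label{nu}
\sum_{d_J\leq R}\nu_J\ll R^{2-1/r}.
\end{equation}
The number being averaged is right invariant under $K$, so it suffices to consider $\xi=(z,1)$ with $z\in A$. Write $y\in\Sigma_J$ as $ho$, where $h_\p\in K_\p\operatorname{diag}(\varpi_\p,\varpi_\p^{-1})$ for $\p\in J$ and $h_\p=1$ otherwise. If $y$ is tied with $o$, there is $\beta\in B^+$ with $\beta h\in K$, $\beta z\in A$ and $t(\beta z)=t(z)$. The image of $\beta$ lies in $\BB(d_J)$, and it determines $y=\beta^{-1}o$. So \eqref{nu} follows from Proposition \ref{propties}.

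There are $|\Omega_S|d_J$ ordered pairs in $\Omega_S$ which differ exactly at the primes of $J\subseteq S$. The group $G$ carries each of them to any pair $(o,y)$ with $y\in\Sigma_J$, so each is tied with probability $\nu_J/|\Sigma_J|$. The number $b_S(\xi)$ of tied ordered pairs in $\Omega_S$, diagonal pairs included, therefore has mean
\[
\E b_S=|\Omega_S|\,\theta_S,\qquad\text{where }\theta_S=\sum_{J\subseteq S}\frac{\nu_J}{|\Omega_J|}.
\]
The number $n_S(\xi)$ of $x\in\Omega_S$ with $\xi x\in A$ has mean $\operatorname{vol}(A)|\Omega_S|$. Two applications of the Cauchy--Schwarz inequality give first $n_S^2\leq v_Sb_S$ and then
\begin{equation}\label{vS}
\E v_S\geq\operatorname{vol}(A)^2|\Omega_S|/\theta_S.
\end{equation}
A given set of $l$ primes of $\PP(Q)$ is contained in $S$ with probability at most $(m/|\PP(Q)|)^l$. By \eqref{nu},
\[
\Av_{Q,m}\theta_S\ll\sum_{l\geq0}\left(\frac{m\,(2Q)^{2-1/r}}{|\PP(Q)|\,Q}\right)^l\ll1,
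\]
because the ratio of this series is $O(Q^{-1/(2r)}\log Q)$. The theorem follows from \eqref{vS} and the convexity of $x\mapsto 1/x$.
\end{proof}

\begin{remark}\label{remdim}
For $r=1$, the bound \eqref{nu} gives $\theta_S\ll1+\log d_S$ for every $S$, so \eqref{vS} can be compared directly with Proposition \ref{propsmall}. For $r\geq2$ it only gives $\theta_{S_1}\ll d_{S_1}^{1-1/r}$, a loss which is exponential in $P^M$, against a saving of $e^{-\sqrt P/4}$. This is the reason for the second range of primes and for Lemma \ref{lemRS}.
\end{remark}

\section{Zero divisors}

We compare Theorems \ref{thmrank} and \ref{thmvalues} to prove \eqref{introUC}, and then pass from masses to zeros by the potential theoretic argument of \cite{NV, SZ, Ru, Ma}.

\subsection{Unique continuation}

\begin{theorem}\label{UC}
Let $U\subseteq X$ be open and non-empty. There are a finite set $S\subseteq\PP$ and a constant $C$ such that
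\[
\|\phi\|\leq C\Bigl(\|\phi\|_U+\sum_{\p\in S}\|(T_\p-\lambda_\p)\phi\|\Bigr)
\]
for every multiplier, every automorphic function $\phi$ with this multiplier, and all $\lambda_\p\in\C$.
\end{theorem}

\begin{proof}
Suppose not. Taking $C=n$ and $S$ equal to the first $n$ primes of $\PP$, we find automorphic functions $\phi_n$ with $\|\phi_n\|=1$, and numbers $\lambda_{\p,n}$, for which the bracket is less than $1/n$. Then $|\lambda_{\p,n}|\leq q_\p+2$. After passing to a diagonal subsequence, there are $\lambda_\p\in\C$ such that
\begin{equation}\label{quasi}
\|\phi_n\|_U\to0,\qquad\|(T_\p-\lambda_\p)\phi_n\|\to0\quad\text{for every }\p\in\PP,
\end{equation}
and $|\phi_n|^2\,d\!\operatorname{vol}$ converges weakly to a probability measure on the compact space $X$. Let $Z\subseteq\HH^r$ be the preimage of its support. It is non-empty and does not meet the preimage of $U$.

We check \eqref{nontriv}. If $|\lambda_\p|=q_\p+1$, the pointwise inequality $T_\p|\phi_n|\geq|T_\p\phi_n|$ shows that the norm of $T_\p|\phi_n|$ tends to $q_\p+1$. Since $q_\p\geq16$ we have $2q_\p^{3/4}<q_\p+1$, so \eqref{gap} forces $|\phi_n|\to1$ in $L^2(X)$. This contradicts $\|\phi_n\|_U\to0$.

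Let $t$ and $A$ be attached to $Z$ as in Section \ref{secdist}. Choose an embedded ball $V\subseteq X$ with $\inf_Vt>\max_At$, and apply Section \ref{secrank} to $V$ and $(\lambda_\p)$. We claim that for every finite $S\subseteq\PP$
\begin{equation}\label{compare}
\E v_S\leq\rk(\C^{\Omega_S}).
\end{equation}
For $Q$ and $m$ as in \eqref{Qm} and $P$ large, this is incompatible with Theorems \ref{thmrank} and \ref{thmvalues}, so the claim proves the theorem.

Fix $\xi=(z,g)$, and let $x_1,\dots,x_v\in\Omega_S$ be such that the points $\xi x_i$ lie in $A$ and $t(\xi x_1)<\dots<t(\xi x_v)$. To prove \eqref{compare} it is enough to show that the $e_{x_i}$ are linearly independent modulo $N(\xi)$. For $x=ho\in\TT$, with $h\in G$, let $\phi_{n,x}$ be the function $\phi_n(\,\cdot\,,gh)$ on $\HH^r$. If $gh\in\beta K$ with $\beta\in B^+$, the measures $|\phi_{n,x}|^2\,d\!\operatorname{vol}$ converge to a measure with support $\beta Z$, whose distance from $z$ is $t(\xi x)$. Writing $\|\cdot\|_{s}$ for the $L^2$-norm on the ball of centre $z$ and radius $s$, we therefore have
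\begin{equation}\label{contact}
\lim_n\|\phi_{n,x}\|_s=0\ \text{ if }s<t(\xi x),\qquad\liminf_n\|\phi_{n,x}\|_s>0\ \text{ if }s>t(\xi x).
\end{equation}
Suppose that $\sum_ia_ie_{x_i}\in N(\xi)$ with the $a_i$ not all zero. Then there are finitely many $x'$ with $\xi x'\in V$, and constants $b_{x'}$, such that $\sum_ia_ie_{x_i}-\sum_{x'}b_{x'}e_{x'}$ is a finite linear combination of Hecke relations. By \eqref{quasi},
\[
\Bigl\|\sum_ia_i\phi_{n,x_i}-\sum_{x'}b_{x'}\phi_{n,x'}\Bigr\|_s\longrightarrow0\qquad\text{for every }s>0.
\]
Let $i$ be the least index with $a_i\neq0$. Choose $s>t(\xi x_i)$ smaller than $\inf_Vt$ and than all $t(\xi x_{i'})$ with $i'>i$. By \eqref{contact}, the term $a_i\phi_{n,x_i}$ does not tend to $0$ in this norm, while all the other terms do. This contradiction proves \eqref{compare}.
\end{proof}

\subsection{Equidistribution}
Let $f$ be a Hecke eigenform of weight $k$. On a polydisc of radius comparable to $1/|k|$, centred in a fixed compact set, the function $\prod_iy_i^{k_i}$ varies by a bounded factor. So the mean value inequality and Theorem \ref{UC} give
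\begin{equation}\label{twosided}
\sup_X|\phi_f|\ll|k|^r\|\phi_f\|,\qquad\|\phi_f\|\ll_U\sup_U|\phi_f|
\end{equation}
for every non-empty open set $U\subseteq X$. We denote by $[\dv f]$ the current of integration on the zero divisor of $f$ in $\HH^r$, counted with multiplicities.

\begin{theorem}\label{main}
Let $(f_n)$ be a sequence of Hecke eigenforms on $X$ of weights $k_n=(k_{n,1},\dots,k_{n,r})$ with $|k_n|\to\infty$. Then
\[
\frac{1}{|k_n|}\left([\dv f_n]-\frac{1}{4\pi}\sum_{i=1}^rk_{n,i}\frac{dx_i\wedge dy_i}{y_i^2}\right)\longrightarrow0
\]
weakly as currents on $\HH^r$, and hence on $X$.
\end{theorem}

\begin{proof}
Normalize $\|\phi_{f_n}\|=1$ and put $u_n=|k_n|^{-1}\log|\phi_{f_n}|^2$. By the Poincar\'e--Lelong formula, the current in the statement is $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial u_n$. It is thus enough to show that every subsequence has a further subsequence along which $u_n\to0$ in $L^1_{\mathrm{loc}}$.

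We may assume that $k_n/|k_n|$ converges to some $\alpha\in\R^r$. By \eqref{twosided} we have $u_n\leq o(1)$ uniformly, and the supremum of $u_n$ on any fixed ball is at least $-o(1)$. So the plurisubharmonic functions $|k_n|^{-1}\log|f_n|^2$ are locally uniformly bounded above and do not tend locally uniformly to $-\infty$. By \cite[Theorem 4.1.9]{Ho}, along a subsequence they converge in $L^1_{\mathrm{loc}}$ to a subharmonic function $w$. Then $u_n$ converges to the upper semicontinuous function $u=w+\sum_i\alpha_i\log y_i$, and $u\leq0$ almost everywhere. By the same theorem (Hartogs' lemma), for every closed ball $\mathcal{C}$ we have
\[
\sup_{\mathcal{C}}u\geq\limsup_n\sup_{\mathcal{C}}u_n\geq0.
\]
Upper semicontinuity gives $u\geq0$ everywhere. So $u=0$ almost everywhere, as required.
\end{proof}

We end with a consequence for the power series expansions which take the place of Fourier expansions on compact quotients (\emph{cf.} \cite{VW}). Fix $z_0\in\HH^r$, for instance a CM point, and put $w_i=(z_i-z_{0,i})/(z_i-\bar z_{0,i})$. A modular form of parallel weight $(k,\dots,k)$ can be written as
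\[
f(z)=\prod_{i=1}^r(1-w_i)^k\sum_{n\in\Z_{\geq0}^r}a_n(f)w^n.
\]

\begin{corollary}
Let $\alpha\in\R_{>0}^r$ and $\eta>0$. If $k$ is large enough, every Hecke eigenform $f$ of parallel weight $k$ has a coefficient $a_n(f)\neq0$ with $|n/k-\alpha|<\eta$, where $|\cdot|$ is the Euclidean norm.
\end{corollary}

\begin{proof}
For $s\in\R_{<0}^r$ put $h(s)=-\frac12\sum_i\log(1-e^{2s_i})$; the gradient of $h$ maps $\R_{<0}^r$ onto $\R_{>0}^r$. At a point with $|w_i|=e^{s_i}$ for all $i$, the value of $|\phi_f|$ is a constant multiple of $e^{-kh(s)}|\sum_na_nw^n|$. Scale $f$ so that the supremum of the latter function is $1$. Cauchy's inequalities give $|a_n|e^{n\cdot s}\leq e^{kh(s)}$ for all $s$.

Suppose that $a_n=0$ whenever $|n/k-\alpha|<\eta$. Let $s$ vary in a fixed small ball on which $|\nabla h(s)-\alpha|<\eta/2$. If $a_n\neq0$, then $\ell=n-k\nabla h(s)$ has length at least $\eta k/2$. Apply Cauchy's inequality at $s+\theta\ell/|\ell|$, where $\theta>0$ is small in terms of $\alpha$ and $\eta$. By Taylor's formula,
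\[
|a_n|e^{n\cdot s-kh(s)}\leq e^{O(k\theta^2)-\theta|\ell|}\leq e^{-\theta|\ell|/2}.
\]
Summing over $n$, we get $|\phi_f|\ll e^{-\theta\eta k/8}\sup_X|\phi_f|$ on a fixed non-empty open set. For large $k$ this contradicts \eqref{twosided}.
\end{proof}

\end{document}
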